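# Level raising for $\mathrm{GL}_n$ without banal or genericity hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a regular algebraic isobaric sum of conjugate self-dual cuspidal representations over a CM field $E$ whose maximal totally real subfield $F$ has even degree. Suppose that at a split place $w$ the summands are Steinberg representations whose segments fit together modulo $\ell$. We show that $\pi$ is congruent to a cuspidal representation that is Steinberg at $w$, provided that one $\ell$-adic place of $F$ splits in $E$. There is no further condition on $\ell$, the weight, the ramification or the residual representation. The splitting hypothesis can be replaced by a residual condition, under which we also raise the level on definite unitary groups without changing it away from $w$. This contains Karnataki's theorem, and removes the genericity and ordinarity hypotheses from Thorne's.

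## 1. Introduction

### 1.1. Results

Let $E$ be an imaginary CM field, with maximal totally real subfield $F$ and complex conjugation $c$. Call a finite place of $E$ *split* if it is split over $F$. Fix any prime $\ell$, and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ by an isomorphism $\iota$. The symbol $\equiv$ means congruence modulo the maximal ideal of $\overline{\mathbb Z}_\ell$. A bar denotes semisimplified reduction, and $\epsilon$ is the cyclotomic character.

Fix a split place $w\nmid\ell$, with uniformizer $\varpi_w$ and residue field of size $q$. Write $\mathrm{St}_n(\alpha)$ for the Steinberg representation of $\mathrm{GL}_n(E_w)$ twisted by the unramified character $\varpi_w\mapsto\alpha$.

Let $\pi=\pi_1\boxplus\dots\boxplus\pi_s$ be a regular algebraic automorphic representation of $\mathrm{GL}_n(\mathbb A_E)$, where $\pi_i$ is conjugate self-dual and cuspidal on $\mathrm{GL}_{n_i}(\mathbb A_E)$. Its Galois representation is $r(\pi)=\bigoplus r_i$, with $r_i$ attached to $\pi_i|\cdot|^{(n_i-n)/2}$. Its Langlands parameter at $\tau:E\to\mathbb C$ is $\bigoplus_j(\tau/\bar\tau)^{a_{\tau,j}}$. We call $a_{\tau,1}>\dots>a_{\tau,n}$ the *exponents* at $\tau$.

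We consider the following conditions.

* **(LR)** $\pi_{i,w}\cong\mathrm{St}_{n_i}(\alpha_i)$ for all $i$, and $\alpha_{i+1}\equiv q^{(n_i+n_{i+1})/2}\alpha_i$ for $i<s$.
* **(D)** For some $g\in G_{E(\zeta_{\ell^\infty})}$, no two of the matrices $\bar r_i(g)$ have a common eigenvalue.
* **(O)** All $\ell$-adic places are split, and $\pi$ is $\iota$-ordinary.

**Theorem 1.** *Suppose that $[F:\mathbb Q]$ is even and that $\pi$ satisfies* (LR). *Suppose that at least one $\ell$-adic place is split, or that* (D) *holds. Then there is a regular algebraic, conjugate self-dual, cuspidal representation $\Pi$ of $\mathrm{GL}_n(\mathbb A_E)$, of the same weight as $\pi$, with*
$$\bar r(\Pi)\cong\bar r(\pi),\qquad \Pi_w\cong\mathrm{St}_n(\alpha),\qquad \alpha\equiv q^{(n-n_1)/2}\alpha_1 .$$
*If* (O) *holds, then $\Pi$ can be chosen $\iota$-ordinary.*

We deduce this from a result that controls the level. For $s=2$, consider one more condition.

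* **(P)** There is a split place $\lambda\mid\ell$ such that, at every $\tau$ inducing $\lambda$, each exponent of $\pi_1$ exceeds each exponent of $\pi_2$.

**Theorem 2.** *Let $F\ne\mathbb Q$, and let $I$ be the unitary group of a hermitian space over $E$ that is definite at every real place. Let $\sigma$ be an automorphic representation of $I$ whose base change $\pi=\pi_1\boxplus\pi_2$ satisfies* (LR) *and one of* (D), (P), (O). *Let $K=\prod K_y$ be a small level away from $w$* (§2.1) *with $\sigma^K\neq0$.*

*Then there is an automorphic representation $\Sigma$ of $I$ with*
$$\Sigma_\infty\cong\sigma_\infty,\qquad \bar r(\Sigma)\cong\bar r(\pi),\qquad \Sigma_w\cong\mathrm{St}_n(\alpha),\qquad\alpha\equiv q^{n_2/2}\alpha_1 .$$
*In case* (D) *we have $\Sigma^K\ne0$. In cases* (P) *and* (O) *we have $\Sigma^{K^\ell}\neq0$. In case* (O), *$\Sigma$ is $\iota$-ordinary.*

### 1.2. Earlier results, and what is new

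Thorne [Th14] and Karnataki [Ka] treat $s=2$. Karnataki's theorem assumes that:

* $[F:\mathbb Q]$ is even, and $\ell$ is *banal*, meaning $\ell\nmid|\mathrm{GL}_n(\mathbb F_q)|$;
* tame inertia at $w$ has exactly two Jordan blocks in $\bar r(\pi)$;
* the weight is strictly regular and small compared with $\ell$;
* $E$ and $\pi$ are unramified at $\ell$, and $\pi$ is unramified at non-split places;
* a sign condition holds, $n_1\ne n_2$, and $n_1n_2$ is even.

Anastassiades and Thorne [AT] treat $n_1=n_2$ under a weak residual hypothesis, but only after a biquadratic extension of $E$.

The strongest result I know in non-banal characteristic is Thorne's [Th22, Theorem A]. It assumes that $\pi$ is ordinary, with summands of parallel weight. It also assumes that $E/F$ is unramified, that $E$ contains a suitable imaginary quadratic field, and that $\bar r(\pi)$ is *generic* at an auxiliary place, in the sense of [Bo, CS]. Thorne remarks that removing genericity would give an essentially optimal theorem for his applications, and that he does not know how to prove the vanishing statement that would permit this.

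Gee [Gee] raises the level when the residual image is large. Yang [Ya] proves cases of Ihara's lemma and raises the level of representations unramified at $w$. He needs $\ell$ banal, a residual genericity condition, and $E_w$ absolutely unramified of degree greater than one. These two results concern different initial representations, and are complementary to ours.

The following points are new.

1. If one $\ell$-adic place is split, Theorem 1 imposes no residual hypothesis and no ordinarity. Of the hypotheses listed above, only the parity of $[F:\mathbb Q]$ remains. In the ordinary case, it removes the genericity hypothesis from Thorne's theorem. For example, $\ell=2$ and trivial $\bar r(\pi)$ are allowed.
2. Karnataki's hypotheses imply (LR) and (D), by Corollary 5.3. So Theorem 1 contains his theorem even when no $\ell$-adic place is split.
3. Under (D), Theorem 2 preserves both the weight and the level away from $w$, for every $\ell$.

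I do not treat the case in which no $\ell$-adic place is split and (D) fails.

### 1.3. Method

We use two ideas of Thorne. Level raising follows from the vanishing of a cohomology group in degree $n-2$ [Th14]. A non-algebraic twist of $r_1$ turns the congruence (LR) into an equality [Th22].

We add two steps. First, we replace residual vanishing theorems by a single Hecke operator that kills the cohomology below the middle degree at all levels (§3). Then only the characteristic zero twist has to be generic, and we show that this can always be arranged. An analogous annihilator for $U(n,n)$ is constructed in [AHTW], using Fargues–Scholze theory. Our argument is more elementary and closer to Boyer's [Bo].

Second, we realize the twist without ordinarity (§§4–6). We use either a parabolic Hida family at one place, or a limit of characters ramified at Taylor–Wiles primes. The limit is taken along an ultrafilter, as in [Sch].

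## 2. Preliminaries

From now on $F\ne\mathbb Q$, $n\ge2$, and $I$ is as in Theorem 2. For a split place $y$, we identify the corresponding local factor of $I$ with $\mathrm{GL}_n(E_y)$. Put $G=\mathrm{GL}_n(E_w)$. Let $\mathbb A^{\infty,w}$ denote the finite adeles of $F$ away from the place below $w$.

Let $L/\mathbb Q_\ell$ be a sufficiently large finite extension, with integers $\mathcal O$ and uniformizer $\varpi$. Frobenius elements are geometric unless stated otherwise.

### 2.1. Automorphic forms

A *level* is a compact open subgroup $K\subset I(\mathbb A^{\infty,w})$. It is *small* if, for some odd prime $p_0\nmid\ell q$, it acts trivially modulo $p_0$ on some $\mathcal O_E\otimes\mathbb Z_{p_0}$-lattice in the hermitian space.

Let $W$ be an $\mathcal O$-module with a continuous action of $K$. Let $\mathcal A(K,W)$ be the space of functions $f:I(F)\backslash I(\mathbb A^\infty)\to W$ that are smooth under $G$ and satisfy $f(xk)=k^{-1}f(x)$ for $k\in K$. If $K$ is small and $U\subset G$ is compact open, then $\mathcal A(K,W)^U$ is a finite sum of copies of $W$, functorially in $W$.

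Let $W_\mu$ be a $K_\ell$-stable lattice in the algebraic representation of highest weight $\mu$. Then $\mathcal A(K,W_\mu)\otimes\overline{\mathbb Q}_\ell$ is the sum of the spaces $(\sigma^\infty)^K$, over the automorphic $\sigma$ with $\sigma_\infty\cong W_\mu^\vee$. We say that these $\sigma$ have weight $\mu$.

We use two known results.

**(A1) Base change** ([La, Cor. 5.3], [Car]; see also [AT, §3]). Every $\sigma$ has a base change of the same weight. It is an isobaric sum of conjugate self-dual discrete representations, and its component at a split place $y$ is $\sigma_y$. In particular, it is cuspidal if $\sigma_w$ is a twist of Steinberg. There is a continuous semisimple representation $r(\sigma)$ of $G_E$, unramified almost everywhere, such that for split $y\nmid\ell$,
$$\mathrm{WD}(r(\sigma)|_{G_{E_y}})^{F\text{-ss}}\cong\mathrm{rec}(\sigma_y|\cdot|^{(1-n)/2}).$$

**(A2) The multiplicity formula** ([Mok]; [KMSW], for generic parameters and pure inner forms). Let $\pi=\pi_1\boxplus\pi_2$ be as in §1. For each place $x$ of $F$ there is a component group $S_x$ and a map $\{\pm1\}^2\to S_x$. These depend only on $\pi_{1,x}$ and $\pi_{2,x}$, and $S_x$ is trivial if $x$ splits.

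The characters $\varepsilon_x$ of $S_x$ index pairs consisting of a local hermitian space and a representation of its unitary group with base change $\pi_x$. A family $(\varepsilon_x)$, almost all trivial, comes from a global hermitian space and an automorphic representation if and only if $\prod\varepsilon_x$ is trivial on $\{\pm1\}^2$.

For real $x$, we have $S_x=\{\pm1\}^n$, with factors indexed by the ordered exponents. The two definite spaces correspond to the two alternating characters (see [At]).

The inputs on which the endoscopic classification was originally conditional are supplied by [AGIKMS] and [HD]. We use (A2) only through the next lemma.

**Lemma 2.1.**

(a) *Let $\sigma$ have base change $\pi_1\boxplus\pi_2$. Let $\chi$ be a conjugate self-dual Hecke character of finite order that is trivial at all non-split places. Then $\pi_1\chi\boxplus\pi_2$ is the base change of an automorphic representation $\sigma_\chi$ of $I$. It agrees with $\sigma$ at non-split places. At split places where $\chi$ is unramified, it has the same restriction as $\sigma$ to compact subgroups.*

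(b) *Suppose that $[F:\mathbb Q]$ is even. Suppose that, at every $\tau$ in some CM type, the exponents of $\pi_1$ exceed those of $\pi_2$. Then $\pi_1\boxplus\pi_2$ is a base change from some definite $I$.*

*Proof.* For (a), keep the same characters $\varepsilon_x$. An unramified twist of the inducing data does not change the restriction of an induced representation to a maximal compact subgroup.

For (b), take $\varepsilon_x$ trivial at finite places, and take the same alternating character at every real place. The real places then give the same quadratic character of $\{\pm1\}^2$, and their number is even. ∎

For $\gamma\in G_E$ there is an endomorphism $T_\gamma$ of $\mathcal A(K,W_\mu)$ that acts on each $\sigma$ by $\operatorname{tr}r(\sigma)(\gamma)$. Indeed, on $\mathcal A(K,W_\mu)^U$ this is a Hecke operator when $\gamma$ is a Frobenius element at a good split place. Such elements are dense, and the Hecke algebra is closed.

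Let $e_{\bar r}$ be the idempotent, obtained by localizing the unramified Hecke algebra, that cuts out the $\sigma$ with $\bar r(\sigma)\cong\bar r(\pi)$.

### 2.2. Jacquet modules and slopes

Let $y$ be a split place, and let $P=MN$ be a standard parabolic subgroup of $\mathrm{GL}_n(E_y)$. Let $J_M\subset M(\mathcal O_y)$ be a subgroup containing the principal congruence subgroup of level $b\ge1$. Put
$$J(b)=\bar N(\varpi_y^b\mathcal O_y)\,J_M\,N(\mathcal O_y),\qquad t_{y,j}=\mathrm{diag}(\varpi_y1_j,1_{n-j}).$$
Let $\rho$ be an admissible representation, with normalized Jacquet module $r_P\rho$. We use the following facts ([Cas, §§3.3, 4.1], [BK, §7], [MP, Prop. 6.7]).

**(J)** The map $\rho^{J(b)}\to(r_P\rho)^{J_M}$ is surjective, and it is bijective if $b=1$. If $t$ is a product of elements $t_{y,j}$, it carries the Hecke operator $[J(b)tJ(b)]$ to $\delta_P(t)^{-1/2}[J_MtJ_M]$.

Now let $y\mid\ell$, and normalize the valuation by $\mathrm{val}(\tau\varpi_y)=1$ for $\tau$ inducing $y$. When working at such a place, we take the $y$-factor of $W_\mu$ to be an algebraic representation over $\mathcal O$. If $\nu$ is its lowest weight, then $\nu(t_{y,j})^{-1}t_{y,j}$ preserves $W_\mu$.

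The exponents at $\tau$ are the numbers $i-\frac{n+1}2-\mu_{\tau,i}$. So, if $t_{y,j}$ is central in $M$,
$$\mathrm{val}\big(\nu(t_{y,j})^{-1}\delta_P(t_{y,j})^{-1/2}\big)=s_{y,j},\qquad s_{y,j}:=\sum_{\tau\mid y}(a_{\tau,1}+\dots+a_{\tau,j}).\tag{2.1}$$

By integrality of the normalized Hecke operators, every character $(\chi_1,\dots,\chi_n)$ in the normalized Borel Jacquet module of $\pi_y$ satisfies
$$\mathrm{val}\big(\chi_1\cdots\chi_j(\varpi_y)\big)\ge-s_{y,j}\qquad(1\le j\le n).\tag{2.2}$$
The representation $\pi$ is $\iota$-ordinary exactly when, for every $y\mid\ell$, some character gives equality for all $j$ (see [Ger] and [CT, §2]). By duality it suffices to check one place in each conjugate pair.

For a conjugate self-dual Hecke character with exponents all in $\mathbb Z$ or all in $\frac12+\mathbb Z$, (2.2) is always an equality, because the associated $\ell$-adic character takes unit values. After twisting by such a character, the inequality and the definition apply to each $\pi_i$ with its own exponents.

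**Lemma 2.2.** *Suppose that all $\ell$-adic places are split, and let $Y$ contain one from each conjugate pair. If $\pi$ is ordinary, so is each $\pi_i$. Conversely, $\pi_1\boxplus\pi_2$ is ordinary if both summands are ordinary and the exponents of $\pi_1$ exceed those of $\pi_2$ at all $\tau$ above $Y$.*

*Proof.* The characters in the Jacquet module of $\pi_y$ are the shuffles of those of the $\pi_{i,y}$. For a given shuffle and a given $j$, add the inequalities (2.2) for the relevant initial segments of the $\pi_i$. The resulting lower bound is at least $-s_{y,j}$. So equality for $\pi$ forces equality for each $\pi_i$. For the converse, concatenate the two ordinary characters. ∎

### 2.3. Cohomology at $w$

Let $G^0\subset G$ be the subgroup of elements with unit determinant, and let $\mathcal B$ be the building of $\mathrm{PGL}_n(E_w)$. For a smooth $G$-module $\mathcal M$, put
$$C^i(\mathcal M)=\mathrm{Hom}_{G^0}(C_i(\mathcal B),\mathcal M)=\bigoplus_f\mathcal M^{U_f}\qquad(0\le i\le n-1).$$
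Here $f$ runs over the $i$-dimensional faces of a chamber, and $U_f$ is the parahoric subgroup fixing $f$. The differentials are signed sums of inclusions. Let $C_\bullet(\mathcal M)$ be the chain complex with the same terms, and with traces in place of inclusions.

Write $H^i(\mathcal M)$ and $H_i(\mathcal M)$ for the cohomology and homology. An element of $G$ with determinant $\varpi_w$ induces an automorphism $\mathbf z$ of $C^\bullet(\mathcal M)$.

The following facts hold over $\overline{\mathbb Q}_\ell$ ([Ze], [BW, Ch. X–XI]).

**(C1)** The irreducible representations with the cuspidal support of $\mathrm{St}_n(\alpha)$ are the generalized Steinberg representations $v_\Theta(\alpha)$, for $\Theta\subset\{1,\dots,n-1\}$. Here $v_\emptyset(\alpha)=\mathrm{St}_n(\alpha)$. The standard module of $v_\Theta(\alpha)$ is a product of $|\Theta|+1$ twisted Steinberg representations. Its constituents are the $v_{\Theta'}(\alpha)$ with $\Theta'\subset\Theta$.

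**(C2)** The groups $H^i(v_\Theta(\alpha))$ and $H_i(v_\Theta(\alpha))$ are one-dimensional for $i=n-1-|\Theta|$, and zero otherwise. The operator $\mathbf z$ acts on the cohomology by $\alpha$. Other irreducible representations have no cohomology. A unitary $v_\Theta(\alpha)$ is either Steinberg or one-dimensional.

Let $U(k)\subset G$ be a parahoric subgroup with reductive quotient $\mathrm{GL}_k\times\mathrm{GL}_1^{n-k}$.

**Lemma 2.3.** *Let $n\ge3$. If $\rho$ is irreducible and $\rho^{U(3)}\ne0$, then the monodromy operator of $\rho$ has rank at most $n-3$. If $|\Theta|\ge2$, then $v_\Theta(\alpha)^{U(3)}\ne0$.*

*Proof.* Consider a product of unramified twists of $\mathrm{St}_{m_1},\dots,\mathrm{St}_{m_j}$. As a module for the finite Hecke algebra, its space of Iwahori invariants corresponds to $\mathrm{Ind}_{S_{m_1}\times\dots\times S_{m_j}}^{S_n}\mathrm{sgn}$. By Mackey's formula, it has $U(k)$-fixed vectors if and only if $j\ge k$. Applied to the standard module of $\rho$, this gives the first claim.

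Now put $k=|\Theta|+1$. The standard module of $v_\Theta(\alpha)$ has $U(k)$-fixed vectors. By (C1), its other constituents do not. Hence $v_\Theta(\alpha)^{U(k)}\ne0$. ∎

Let $K$ be small, and let $\mathcal M$ be a $G$-stable direct summand of $\mathcal A(K,W)$. Here $W$ is $W_\mu$, possibly twisted by a character of $K$ of finite order. For $\beta\in\mathcal O^\times$, let $\mathrm{EP}_\beta(\mathcal M)$ be the Euler characteristic of the summand of $C^\bullet(\mathcal M/\varpi)$ on which $\mathbf z-\beta$ is nilpotent.

The module $\mathcal M\otimes\overline{\mathbb Q}_\ell$ is a sum of irreducible unitary representations. So (C2) gives
$$\mathrm{EP}_\beta(\mathcal M)=(-1)^{n-1}\,\mathrm{st}_\beta(\mathcal M)+\mathrm{one}_\beta(\mathcal M).\tag{2.3}$$
The two terms count the Steinberg and the one-dimensional summands $v_\Theta(\alpha)$ with $\alpha\equiv\beta$. By strong approximation, $\sigma_w$ is one-dimensional only if $\sigma$ is.

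## 3. A uniform annihilator

Let $p\nmid\ell q$ be a prime that splits completely in $E$, and let $u\mid p$. Put $G_u=\mathrm{GL}_n(E_u)$, $K_u=\mathrm{GL}_n(\mathbb Z_p)$ and $\mathcal H_u=\mathcal O[K_u\backslash G_u/K_u]$. Assume $\zeta_p\in\mathcal O$. A level $K$ is *maximal at $p$* if it is the product of $K^p$ and the groups $\mathrm{GL}_n(\mathbb Z_p)$ at the places above $p$.

**Proposition 3.1.** *Let $\rho$ be an irreducible unramified principal series representation of $G_u$ over $\overline{\mathbb Q}_\ell$. There is $\Delta\in\mathcal H_u$, acting by a non-zero scalar on $\rho^{K_u}$, such that*
$$\Delta\cdot H^i(\mathcal A(K,W))=0=\Delta\cdot H_i(\mathcal A(K,W))\qquad(i<n-1).$$
*This holds for every small $K$ that is maximal at $p$, and every $\mathcal O$-module $W$ of finite cardinality with a continuous action of $K^p$.*

*Proof.* The complex $C_\bullet(\mathcal A(K,W))$ is the Pontryagin dual of $C^\bullet(\mathcal A(K,W^\vee))$. Under this duality, $[K_ugK_u]$ is adjoint to $[K_ug^{-1}K_u]$. So it suffices to treat cohomology: we then multiply the operator for $\rho$ by the adjoint of the operator for $\rho^\vee$.

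**Step 1: uniformization.** Let $C$ be a completed algebraic closure of $E_w$, and let $\Omega$ be Drinfeld's space of dimension $n-1$. Varshavsky's First Main Theorem [Va] concerns the unitary group $I'$ of a division algebra over $E$ with the following properties:

* it has signature $(1,n-1)$ at one real place, and is compact at the others;
* at $w$, it is the unit group of a division algebra;
* $I'(\mathbb A^{\infty,w})\cong I(\mathbb A^{\infty,w})$.

Let $X_K$ be its complex projective Shimura variety, with level $K$ away from $w$ and maximal level at $w$. For a suitable isomorphism $\mathbb C\cong C$, the theorem gives
$$X_K^{\rm an}\cong I(F)\backslash\big(\Omega_C\times G/G^0\times I(\mathbb A^{\infty,w})/K\big)=\coprod_j\Gamma_j\backslash\Omega_C,\tag{3.1}$$
compatibly with the action of $I(\mathbb A^{\infty,w})$ on the towers.

Varshavsky states this for the groups of $F$-similitudes. On either side, the unitary tower embeds in the similitude tower as the $I'(\mathbb A^\infty)$-orbit of one connected component. The adelic similitude group permutes the components transitively, so a translate of his isomorphism restricts to (3.1). Translating only changes the identification of the adelic groups by a conjugation. This is the argument of [Ka, §3.2].

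The $\Gamma_j$ act freely on $\mathcal B$, so $H^i(\mathcal A(K,W))=\bigoplus_jH^i(\Gamma_j,W)$. By Schneider and Stuhler [SS, §§3, 5], there is a spectral sequence
$$\bigoplus_jH^i\big(\Gamma_j,H^k(\Omega_C,W)\big)\Longrightarrow H^{i+k}(X_K,W).$$
It is Galois-equivariant for the models $\Gamma_j\backslash\Omega$ over $E_w$, and Frobenius acts on $H^k(\Omega_C,W)$ by $q^k$. Only the rows $0\le k\le n-1$ occur.

A differential from row $k$ to row $0$ is therefore killed by $q^k-1$. Hence the edge map
$$H^i(\mathcal A(K,W))\to H^i(X_K,W)$$
has kernel killed by $c_1=\prod_{k=1}^{n-1}(q^k-1)$. The edge map commutes with pullbacks and traces in the tower, so it is $\mathcal H_u$-linear.

**Step 2: integral models at $p$.** The variety $X_K$ is open and closed in a PEL Shimura variety for the group of $\mathbb Q$-similitudes. To see this, enlarge the level of $X_K$ by a sufficiently small open subgroup of the similitude group that it normalizes, taking hyperspecial level at $p$. The resulting map is injective because $\mathbb Q_{>0}\cap\widehat{\mathbb Z}^\times=1$. The embedding is compatible with the $G_u$-towers, and $W$ extends through a cover of level prime to $p$.

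Choose $\mathbb C\cong\overline{\mathbb Q}_p$ so that the embedding of signature $(1,n-1)$ induces $u$. The PEL moduli problem gives a smooth projective scheme $\mathcal X_0$ over $\overline{\mathbb Z}_p$, of relative dimension $n-1$ [Ko]. On it, $W$ is a local system.

The universal $p$-divisible group is the product of $\mathcal G^n$, its dual, and étale and multiplicative groups. Here $\mathcal G$ has dimension $1$ and height $n$. Drinfeld bases of $\mathcal G[p^j]$ define finite flat covers $f_j:\mathcal X_j\to\mathcal X_0$. The action of $G_u$ on the generic fibres extends to the tower $(\mathcal X_j)$, and commutes with covers of level prime to $p$ [HT, II.2, III.4]. (In [HT], $E$ contains an imaginary quadratic field. In this construction, that field serves only to select one place above each $p$-adic place of $F$.)

Write $\bar X_j$ for the geometric special fibre. By smooth and proper base change, $H^i(X_K,W)$ is a direct summand of $H^i(\bar X_0,W)$. Specialization gives a $G_u$-equivariant map
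$$\mathcal S^i:=\varinjlim_jH^i(\bar X_j,W)\longrightarrow\mathcal T^i:=\varinjlim_{U\subset K_u}H^i(X_{K^uU},W).$$
Its image contains the image of $H^i(X_K,W)$.

**Step 3: a generic type does not occur in $\mathcal S^i$.** Let $I_1\subset K_u$ consist of the matrices that are upper unipotent modulo $p$. Let $e_\psi$ be the idempotent of the character $\psi(g)=\zeta_p^{\sum g_{k,k+1}}$ of $I_1$. It is defined over $\mathcal O$, because $I_1$ is pro-$p$. We claim that
$$e_\psi\mathcal S^i=0\qquad(i<n-1).\tag{3.2}$$

Fix $j\ge1$, and let $\mathcal F=e_\psi f_{j*}W$ on $\bar X_0$. Let $x$ be a geometric point at which the connected part of $\mathcal G$ has height $h$. The points above $x$ are the surjections $\phi:(\mathbb Z/p^j)^n\to(\mathbb Z/p^j)^{n-h}$.

Suppose that $h\ge2$. The kernel of $\phi$ is a direct summand of rank $h$. So it contains a vector $v$ whose reduction modulo $p$ is non-zero and has last coordinate zero. Let $k<n$ be the index of the last non-zero coordinate of this reduction.

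Consider the matrix that adds $v$ to the $(k+1)$-st basis vector and fixes the others. It lifts to an element $g\in I_1$ that fixes $\phi$ and has $\psi(g)\ne1$. Since $1-\psi(g)$ is a unit, every $\psi$-equivariant function on the fibre vanishes at $\phi$. Hence $\mathcal F_x=0$.

The locus $\bar X_0^{\rm ord}$ where $h=1$ is the ordinary locus. It is affine, since the Hasse invariant is a section of an ample line bundle. Over this locus, $f_j$ is a universal homeomorphism followed by a finite étale map, so $\mathcal F$ is lisse there. Artin vanishing and Poincaré duality give
$$e_\psi H^i(\bar X_j,W)=H^i_c(\bar X_0^{\rm ord},\mathcal F)=0\qquad(i<n-1).$$
This proves (3.2).

**Step 4: the operator.** Give the first congruence subgroup of $K_u$ volume $1$. Its invariants in $\rho$ are the functions on the finite flag variety. These contain every character of the finite unipotent group, so $e_\psi\rho\ne0$.

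Since $\rho$ is irreducible, there are $f,f'\in C_c^\infty(G_u,\mathcal O)$ such that
$$\Delta_0=1_{K_u}*f*e_\psi*f'*1_{K_u}$$
acts non-trivially on $\rho^{K_u}$. By (3.2), convolution with $\Delta_0$ kills the image of $H^i(X_K,W)$ in $\mathcal T^i$.

Put $c_2=|\mathrm{GL}_n(\mathbb F_p)|$. On $K_u$-invariants, this convolution is $c_2$ times the Hecke operator $\Delta_0\in\mathcal H_u$. By the trace map, the kernel of $H^i(X_K,W)\to\mathcal T^i$ is killed by $c_2$. So $\Delta=c_1c_2^2\Delta_0$ has the required property. It does not depend on $K$ or $W$. ∎

## 4. A criterion for level raising

Let $\sigma$ have weight $\mu$ and base change $\pi_1\boxplus\pi_2$ satisfying (LR). Put
$$W=W_\mu,\qquad\eta=q^{-n/2}\alpha_2/\alpha_1,\qquad\beta=q^{-n_1/2}\alpha_2 .$$
Then $\eta\equiv1$ and $\beta\equiv q^{n_2/2}\alpha_1$. The product $\mathrm{St}_{n_1}(\eta\alpha_1)\times\mathrm{St}_{n_2}(\alpha_2)$ has the cuspidal support of $\mathrm{St}_n(\beta)$. The $\alpha_i$ have complex absolute value $1$, so $\eta$ is not a root of unity.

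Fix $u\mid p$ as in §3, with $\pi_u$ unramified. Suppose that for each $m\ge1$ we are given:

* a continuous homomorphism $\kappa_m:\mathbb A_E^\times/E^\times\mathbb A_F^\times\to\mathbb Z/\ell^m$, trivial at non-split places and unramified at $w$ and $u$;
* a small level $K_m$ that preserves $W$ and is maximal at $p$;
* a continuous homomorphism $d_m:K_m\to\mathbb Z/\ell^m$, trivial at $p$, with kernel $K_m^1$;
* an idempotent endomorphism $e_m$ of $\mathcal A(K_m^1,W)$ that commutes with $G$, $K_m$, $\mathcal H_u$ and the $T_\gamma$.

Put $A_m=\mathcal O[\mathbb Z/\ell^m]$. For an $A_m$-module $R$, let $k\in K_m$ act on $R$ by $[d_m(k)]^{-1}$, and set
$$\mathcal M_m(R)=e_m\mathcal A(K_m,W\otimes R)=e_m\big(\mathcal A(K_m^1,W)\otimes R\big)^{K_m}.$$
Each $\mathcal M_m(A_m)^U$ is finite free over the local ring $A_m$, and $\mathcal M_m(R)^U=\mathcal M_m(A_m)^U\otimes_{A_m}R$.

For a character $\zeta:\mathbb Z/\ell^m\to\overline{\mathbb Q}_\ell^\times$, the module $\mathcal M_m(\zeta)$ is a space of classical forms on which $K_m$ acts by $\zeta\circ d_m$.

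**Proposition 4.1.** *Assume the following.*

* **(T1)** *For each compact open $U\subset G$, the dimension of $\mathcal M_m(1)^U$ is bounded independently of $m$.*
* **(T2)** *For all $m$ and $\zeta$, the representation $\sigma_{\zeta\circ\kappa_m}$ of Lemma 2.1 contributes to $\mathcal M_m(\zeta)$.*
* **(T3)** *There are $a_w,a_u\in\mathbb Z_\ell$ and $z\in1+\varpi\mathcal O$ such that $\kappa_m(\varpi_w)=a_w$ and $\kappa_m(\varpi_u)=a_u$ modulo $\ell^m$ for all $m$, and $z^{a_w}=\eta$. Moreover, $\rho_u=\pi_{1,u}\chi_u\times\pi_{2,u}$ is an irreducible principal series, where $\chi_u$ is unramified with $\chi_u(\varpi_u)=z^{a_u}$.*

*Then some $\mathcal M_m(\zeta)$ contains $\mathrm{St}_n(\alpha)$ with $\alpha\equiv\beta$.*

*Proof.* Enlarge $L$ so that $r_1$ and $r_2$ are defined over it, and so that it contains $\sqrt p$, $\sqrt q$, the $\alpha_i$ and the Satake parameters of $\pi_u$. Let $\Delta$ be the operator that Proposition 3.1 attaches to $\rho_u$. Define the right exact functor
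$$Q(\mathcal M)=H^{n-1}(\mathcal M)/(\mathbf z-\beta).$$
Suppose that the conclusion is false.

**Step 1: annihilation at finite level.** Let $\mathcal M=\mathcal M_m(A_m)$. Let $H'$ be the summand of $H^{n-1}(\mathcal M)$ on which $\mathbf z-\beta$ is topologically nilpotent. By (C2) and our supposition, $H'$ is finite.

The torsion in $H^{n-1}(\mathcal M)$ is a quotient of $H^{n-2}(\mathcal M/\varpi^k)$ for large $k$. So Proposition 3.1 shows that $\Delta$ kills $H'$, and hence its quotient $Q(\mathcal M)$. The functor $Q$ commutes with $-\otimes_{A_m}R$. Using Proposition 3.1 once more, for every $R$ of finite cardinality we obtain
$$\Delta\cdot Q(\mathcal M_m(R))=0,\qquad\Delta\cdot H_{n-2}(\mathcal M_m(R))=0.\tag{4.1}$$

**Step 2: passage to the limit.** For $k\le m$, make $R_k=\mathcal O/\varpi^k$ an $A_m$-algebra by $[1]\mapsto z$. This is possible because $z^{\ell^m}\in1+\varpi^m\mathcal O$. Fix a non-principal ultrafilter $\mathfrak U$ on the indices $m$, and put
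$$\mathcal N=\varinjlim_U\ \varprojlim_k\ \prod\nolimits_{\mathfrak U}\mathcal M_m(R_k)^U .$$
This is a smooth $G$-module, with a commuting action of the polynomial ring $\mathbb T=\mathcal H_u[T_\gamma:\gamma\in G_E]$.

Invariants under finite groups commute with ultraproducts and inverse limits. So $\mathcal N^U$ is the term indexed by $U$. By (T1), it is finite free over $\mathcal O$, and $\mathcal N^U/\varpi^k=\prod_{\mathfrak U}\mathcal M_m(R_k)^U$.

Ultraproducts are exact, and so are inverse limits of finite modules. Therefore (4.1) passes to $V=\mathcal N\otimes\overline{\mathbb Q}_\ell$:
$$\Delta\cdot Q(V)=0,\qquad\Delta\cdot H_{n-2}(V)=0.\tag{4.2}$$

**Step 3: the limiting eigenvalue occurs.** Let $\mathrm{Iw}\subset G$ be an Iwahori subgroup. Let $Z=\mathcal O[X_1^{\pm1},\dots,X_n^{\pm1}]^{S_n}$ be the centre of its Hecke algebra.

There is a homomorphism $\theta_m:\mathbb T\otimes Z\to A_m$ such that $\zeta\circ\theta_m$ is the eigensystem of $\sigma_{\zeta\circ\kappa_m}$ for every $\zeta$. Viewing $\kappa_m$ as a Galois character, it is given by
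$$\theta_m(T_\gamma)=[\kappa_m(\gamma)]\operatorname{tr}r_1(\gamma)+\operatorname{tr}r_2(\gamma).$$
On $\mathcal H_u$ and $Z$, it is obtained by multiplying the parameters of $\pi_1$ by $[a_u]$ and $[a_w]$ respectively.

For every $T\in\mathbb T\otimes Z$ we have
$$\det\nolimits_{A_m}\big(T-\theta_m(T)\mid\mathcal M_m(A_m)^{\rm Iw}\big)=0,$$
because by (T2) this determinant vanishes under every $\zeta$. Let $\theta:\mathbb T\otimes Z\to\mathcal O$ be the limit along $\mathfrak U$ of the composites of $\theta_m$ with $A_m\to R_m$. Then $\det(T-\theta(T)\mid V^{\rm Iw})=0$ for every $T$.

A vector space over $L$ is not a finite union of proper subspaces. So $\theta$ is one of the finitely many eigensystems in $V^{\rm Iw}$.

Let $V_\theta\ne0$ be the subrepresentation generated by the generalized $\theta$-eigenspace. Representations generated by their Iwahori invariants form a direct factor of the category of smooth representations, equivalent to the category of Hecke modules. Thus $V_\theta$ is a $\mathbb T$-stable direct summand of $V$ of finite length. Every $T\in\mathbb T$ with $\theta(T)\neq0$ acts invertibly on it.

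By (T3), $\theta|_Z$ is the character by which $Z$ acts on $\mathrm{St}_n(\beta)^{\rm Iw}$. So every constituent of $V_\theta$ is some $v_\Theta(\beta)$. Also by (T3), $\theta(\Delta)\ne0$. Hence (4.2) gives
$$Q(V_\theta)=0,\qquad H_{n-2}(V_\theta)=0.\tag{4.3}$$

**Step 4: every constituent has $|\Theta|\le1$.** We may assume $n\ge3$. We have $\theta(T_\gamma)=\operatorname{tr}r_\theta(\gamma)$, where
$$r_\theta=\chi r_1\oplus r_2,\qquad\chi(\gamma)=\lim\nolimits_{\mathfrak U}z^{\kappa_m(\gamma)} .$$
The character $\chi$ need not be continuous. It is trivial on inertia at $w$, and $r_\theta$ is a semisimple representation of the abstract group $G_E$.

Let $\gamma_w$ be an element of inertia at $w$ that generates the quotient $\mathbb Z_\ell(1)$. By (LR), $r_\theta(\gamma_w)-1$ has rank $n-2$. The algebra $r_\theta(L[G_E])$ is semisimple. So there is $x\in L[G_E]$ such that $r_\theta(x(\gamma_w-1))$ is an idempotent of rank $n-2$.

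Newton's identities express $\operatorname{tr}\wedge^{n-2}(x(\gamma_w-1))$ as an element $h\in\mathbb T[1/\ell]$, and $\theta(h)=1$. Multiply $h$ by a power of $\ell$ so that it lies in $\mathbb T$.

If an automorphic representation $\sigma'$ has $(\sigma'_w)^{U(3)}\ne0$, then $r(\sigma')(\gamma_w)-1$ has rank at most $n-3$, by Lemma 2.3 and (A1). So $h$ kills the torsion-free module $\mathcal A(K_m^1,W)^{U(3)}$ for every $m$. It therefore kills $V^{U(3)}$.

Since $h$ is invertible on $V_\theta$, we get $V_\theta^{U(3)}=0$. Lemma 2.3 now proves the claim.

**Step 5: contradiction.** Choose an irreducible quotient $v_\Theta(\beta)$ of $V_\theta$, with kernel $V'$.

If $\Theta=\emptyset$, then $Q(V_\theta)$ surjects onto $Q(\mathrm{St}_n(\beta))\ne0$.

If $|\Theta|=1$, note that $H_{n-3}(V')=0$, by Step 4 and (C2). So $H_{n-2}(V_\theta)$ surjects onto $H_{n-2}(v_\Theta(\beta))\ne0$.

Both cases contradict (4.3). ∎

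## 5. Characters and flags

### 5.1. A supply of characters

Let $h_E$ be the class number of $E$, and let $w_E$ be the number of its roots of unity. For an idele $x$, choose a generator $\xi$ of the ideal $(x)^{h_E}$, and put
$$\langle x\rangle=(\xi/\xi^c)^{w_E}\in E^\times,\qquad\Psi(x)=(x/x^c)^{h_Ew_E}\langle x\rangle^{-1}\in\mathbb A_E^\times .$$
By Kronecker's theorem, $\langle x\rangle$ is independent of $\xi$, and it equals $1$ if the ideal $(x)$ is stable under $c$. So $\Psi$ is a continuous homomorphism, trivial on $E^\times\mathbb A_F^\times$. Its components have the following properties.

* For a split place $y$, the component $\Psi_y$ takes values in $\mathcal O_y^\times$. It is trivial at non-split places and unramified outside $y,y^c$. For $y'\ne y,y^c$, we have $\Psi_y(\varpi_{y'})=\langle\varpi_{y'}\rangle^{-1}$.
* For an embedding $\tau$, the component $\Psi_\tau$ is an everywhere unramified, conjugate self-dual Hecke character. Its exponent is $h_Ew_E$ at $\tau$, and $0$ at the other infinite places.

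For split $y$, the divisor of $\langle\varpi_y\rangle$ is $h_Ew_E(y-y^c)$. In particular, $\langle\varpi_y\rangle$ is not a root of unity.

### 5.2. Comparing the flags at $w$ and $w^c$

**Lemma 5.1.** *Let $k$ be $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$. For $i=1,2$, let $\rho_i:G_E\to\mathrm{GL}_{n_i}(k)$ be continuous, with $\rho_i^c\cong\rho_i^\vee\epsilon^{1-n}$. Suppose that:*

* *inertia at $w$ acts through $\mathbb Z_\ell(1)$, and $\rho_i(\gamma_w)$ is regular unipotent;*
* *$\mathrm{Frob}_w$ acts on the fixed line of $\rho_i(\gamma_w)$ by $x_iq^{(n-n_i)/2}$.*

*Let $E'/E$ be an extension of degree $d$ that is Galois over $F$, with $E'=E$ if $k=\overline{\mathbb F}_\ell$. Let $H$ be the Zariski closure of $(\rho_1,\rho_2,\epsilon)(G_{E'})$.*

*Then $H$ contains an element $(g_1,g_2,1)$ such that the only eigenvalue of $g_i$ is $x_i^{2d}$. If $k=\overline{\mathbb F}_\ell$, this element comes from $G_{E(\zeta_{\ell^\infty})}$.*

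*Proof.* Write $\phi=\mathrm{Frob}_w$ and $\gamma=\gamma_w$, and let $\phi',\gamma'$ be their conjugates by $c$.

The matrix $\rho_i(\gamma)$ preserves a unique complete flag. The relation $\phi^{-1}\gamma\phi=\gamma^q$ shows that $\phi$ preserves this flag. It also shows that $\phi$ acts on the successive quotients by
$$x_iq^{(n-n_i)/2+j},\qquad j=0,\dots,n_i-1.$$
By conjugate self-duality, $\phi'$ acts on the successive quotients of the flag of $\gamma'$ by $x_i^{-1}q^{(n-n_i)/2+j}$.

The $d$-th powers of these four elements lie in $G_{E'}$. The images of $\gamma^d$ and $\gamma'^d$ in $H$ are unipotent. So there is $y\in H$ such that $\gamma^d$ and $y\gamma'^dy^{-1}$ lie in a common unipotent subgroup. In characteristic $0$, this follows from the conjugacy of Borel subgroups of $H^\circ$. In characteristic $\ell$, it is Sylow's theorem.

This unipotent subgroup preserves a complete flag in each $\rho_i$. By uniqueness, that flag is the flag of both regular unipotent elements. So $\phi^d\,y\,\phi'^{-d}y^{-1}$ acts on all of its quotients by $x_i^{2d}$. Finally, $\epsilon(\phi)=\epsilon(\phi')$ in $\mathbb Z_\ell^\times$, which gives the assertions about $\epsilon$. ∎

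**Corollary 5.2.** *In the setting of §4, let $\chi:G_E\to\mathcal O^\times$ be continuous and unramified outside $\ell$, with $\chi^c=\chi^{-1}$ and $\chi(\mathrm{Frob}_w)=\eta$. Then there are infinitely many places $u$, above primes that split completely in $E$, for which $\pi_{1,u}\chi_u\times\pi_{2,u}$ is an irreducible unramified principal series.*

*Proof.* Apply Lemma 5.1 to $\chi r_1$ and $r_2$, with $E'$ the Galois closure of $E$ over $\mathbb Q$. Here $x_2/x_1=q^{n/2}$, so $x_1^{2d}\ne x_2^{2d}$.

Consider the regular function
$$(g_1,g_2,e)\longmapsto\prod_{\pm}\det\big(g_1\otimes1-e^{\pm1}\,1\otimes g_2\big).$$
It is non-zero at the element given by the lemma. So it is non-zero on a non-empty open subset of $G_{E'}$. By Chebotarev's theorem, it is non-zero at infinitely many $\mathrm{Frob}_u$ of the required kind.

For such $u$, no Satake parameter of $\pi_{1,u}\chi_u$ is $q_u^{\pm1}$ times a parameter of $\pi_{2,u}$. No such ratio occurs within either factor, because local components of cuspidal representations are generic. ∎

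**Corollary 5.3.** *The hypotheses of the main theorem of* [Ka] *imply* (LR) *and* (D), *after possibly exchanging $\pi_1$ and $\pi_2$. Hence that theorem, including its ordinary version, follows from Theorem 1.*

*Proof.* We need only three of the hypotheses:

* $\pi_w$ has Iwahori-fixed vectors, and its parameters are congruent to those of an unramified twist of Steinberg;
* $\bar r(\pi)(\gamma_w)$ has two Jordan blocks;
* $q$ has order greater than $n$ modulo $\ell$.

By the second, each $\bar r_i(\gamma_w)$ is regular unipotent. So is each $r_i(\gamma_w)$, and hence $\pi_{i,w}\cong\mathrm{St}_{n_i}(\alpha_i)$.

Modulo $\ell$, the two segments partition a segment of length $n$, which is a proper arc in a coset of $q^{\mathbb Z}$. So they are adjacent, which is (LR).

A proper arc determines its initial point. So Lemma 5.1 applies to the $\bar r_i$, with $x_i=\bar\alpha_i$. Since $(\alpha_2/\alpha_1)^2\equiv q^n\not\equiv1$, it gives (D). ∎

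## 6. Proof of Theorem 2

In each case we construct the data of §4.

### 6.1. Case (D)

**The characters.** Choose a prime $p\nmid\ell q$ that splits completely in $E$ and at which $K$ is maximal. Choose $u\mid p$.

Kummer theory for $\langle\varpi_w\rangle$ and $\langle\varpi_u\rangle$ gives a homomorphism $G_{E(\zeta_{\ell^\infty})}\to\mathbb Z_\ell^2$. The inertia groups at $w$ and $u$ map onto non-zero subgroups of the two coordinate axes, so the image is open. Hence the elements $g$ satisfying (D) map onto a non-empty open set of pairs $(a_w,a_u)$.

Choose such a pair with $a_w\ne0$. After enlarging $L$, choose $z\in1+\varpi\mathcal O$ with $z^{a_w}=\eta$. Then $z$ is not a root of unity, so $a\mapsto z^a$ is injective on $\mathbb Z_\ell$. The representation $\rho_u$ in (T3) is reducible for only finitely many values of $z^{a_u}$. So we can perturb $a_u$ to make it irreducible. Fix an element $g$ that satisfies (D) and maps to $(a_w,a_u)$.

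For each $m$, use Chebotarev's theorem to choose a split place $y=y_m\nmid\ell pq$ with $K_y=\mathrm{GL}_n(\mathcal O_y)$. We require that its arithmetic Frobenius agrees with $g$ in $\bar r(\pi)$, on $\zeta_{\ell^m}$, and on the $\ell^m$-th roots of $\langle\varpi_w\rangle$ and $\langle\varpi_u\rangle$. Then $\ell^m\mid q_y-1$.

Let $\kappa_m$ be the composite of $\Psi_y^{-1}$ with the $\ell^m$-th power residue symbol $\mathcal O_y^\times\to\mathbb Z/\ell^m$. Then (T3) holds.

**The levels.** We use parahoric Taylor–Wiles levels, as in [Th12]. Let $P=MN$ have type $(n_1,n_2)$, and let $J\subset K_y$ be the corresponding parahoric subgroup. Put $K_m=K^yJ$. Let $d_m$ be $\kappa_m|_{\mathcal O_y^\times}$ applied to the determinant of the first block of an element of $J$. Let $J^1\subset J$ be its kernel.

For $1\le j\le n_1$, put $\mathbf V_j=[J^1t_{y,j}J^1]$. An irreducible representation of $M$ with $(J^1\cap M)$-fixed vectors is a character twist of an unramified representation, and it has only one fixed line. So, by (J) with $b=1$, the $\mathbf V_j$ commute with each other and with $J$.

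Consider an unramified constituent $\rho_1\otimes\rho_2$ of a Jacquet module. Multiply the Satake parameters of $\rho_1$ by $q_y^{(n-1)/2}$, so that they become Frobenius eigenvalues. Then $\mathbf V_j$ acts by $q_y^{-j(j-1)/2}$ times their $j$-th elementary symmetric function.

Let $e_m$ be $e_{\bar r}$ times the idempotent on whose image all the operators $\mathbf V_j-\operatorname{tr}\wedge^jr_1(\mathrm{Frob}_y)$ are topologically nilpotent.

**Verification of (T2).** Put $\chi=\zeta\circ\kappa_m$. The Jacquet module of $\sigma_{\chi,y}$ has the quotient $\pi_{1,y}\chi_y\otimes\pi_{2,y}$. This contains a line on which $M(\mathcal O_y)$ acts by $\zeta\circ d_m$, and on which $\mathbf V_j$ acts by
$$q_y^{-j(j-1)/2}\chi(\varpi_y)^j\operatorname{tr}\wedge^jr_1(\mathrm{Frob}_y)\equiv\operatorname{tr}\wedge^jr_1(\mathrm{Frob}_y).$$
Also $\bar r(\sigma_\chi)\cong\bar r(\pi)$. So (T2) follows from (J) and Lemma 2.1(a).

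**Verification of (T1).** Let $\sigma'$ contribute to $\mathcal M_m(1)$. Then $\sigma'_y$ has Iwahori-fixed vectors. By (D), its Frobenius eigenvalues split into two multisets, lifting those of $\bar r_1(\mathrm{Frob}_y)$ and of $\bar r_2(\mathrm{Frob}_y)$.

Since $q_y\equiv1$, no element of one multiset is a power of $q_y$ times an element of the other. Hence $\sigma'_y=\rho_1\times\rho_2$, with the $\rho_i$ irreducible and having these supports [Ze]. By (J) and the geometric lemma,
$$e_m(\sigma_y')^J\cong(\rho_1\otimes\rho_2)^{M(\mathcal O_y)}.$$
So $\sigma'_y$ is unramified, and this space is a line. It follows that $\dim\mathcal M_m(1)^U\le\operatorname{rank}\mathcal A(K,W)^U$.

**Conclusion.** By Proposition 4.1, some $\mathcal M_m(\zeta)$ contains $\mathrm{St}_n(\alpha)$ with $\alpha\equiv\beta$.

No one-dimensional $\sigma'$ has $\bar r(\sigma')\cong\bar r(\pi)$, since $\bar r(\sigma')(g)$ is scalar. The natural lattices in $\mathcal M_m(\zeta)$ and $\mathcal M_m(1)$ have the same reduction. So (2.3) shows that $\mathcal M_m(1)$ also contains such a Steinberg representation.

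It belongs to an automorphic representation $\Sigma$. By the verification of (T1), $\Sigma$ is unramified at $y$. Hence $\Sigma^K\ne0$. ∎

### 6.2. Cases (P) and (O)

In case (P), put $Y=\{\lambda\}$, let $P$ have type $(n_1,n_2)$, and put $t=t_{\lambda,n_1}$.

In case (O), let $Y$ contain one place from each conjugate pair above $\ell$, and pick $\lambda\in Y$. Let $P$ be the Borel subgroup of $\prod_{y\in Y}\mathrm{GL}_n(E_y)$, and put $t=\prod_{y\in Y}\prod_{j<n}t_{y,j}$.

In both cases, we use the notation of §2.2 for the product over $Y$. The operator $\mathbf U=\nu(t)^{-1}[J(b)tJ(b)]$ preserves integral automorphic forms.

**The characters.** The element $\langle\varpi_w\rangle\in\mathcal O_\lambda^\times$ has infinite order. So some continuous homomorphism $\mathcal O_\lambda^\times\to\mathbb Z_\ell$ is non-zero on it. Let $\kappa$ be its composite with $\Psi_\lambda$, and let $\kappa_m$ be $\kappa$ modulo $\ell^m$. Then $a_w=\kappa(\varpi_w)$ is non-zero.

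After enlarging $L$, choose $z\in1+\varpi\mathcal O$ with $z^{a_w}=\eta$. Apply Corollary 5.2 to the continuous character $z^\kappa$. It provides $u\mid p$, with $p\nmid\ell q$ and $K$ maximal at $p$, for which (T3) holds with $a_u=\kappa(\varpi_u)$.

**A unit eigenvalue.** We claim that there is an irreducible representation $\rho_0$ of $M$, and a homomorphism $D:M\to\prod_{y\in Y}E_y^\times$, with two properties.

1. The operator $\nu(t)^{-1}\delta_P(t)^{-1/2}t$ acts on $\rho_0$ by a unit.
2. For every $\chi$ of finite order, $\rho_0\otimes(\chi\circ D)$ is a subquotient of the Jacquet module of $(\pi_1\chi\boxplus\pi_2)_Y$.

In case (O), take an ordinary character for $\rho_0$. At each $y$, it is a shuffle of characters coming from $\pi_1$ and $\pi_2$. Let $D$ be the product of the coordinates that come from $\pi_1$.

In case (P), take $\rho_0=\pi_{1,\lambda}\otimes\pi_{2,\lambda}$, and let $D$ be the determinant of the first block. Then $t$ acts by the value at $\varpi_\lambda$ of the central character of $\pi_1$. At each $\tau\mid\lambda$, condition (P) says that this character has exponent $a_{\tau,1}+\dots+a_{\tau,n_1}$. So the value has valuation $-s_{\lambda,n_1}$, and (2.1) gives property 1.

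**The levels.** Choose a principal congruence subgroup $J_M$ with $\rho_0^{J_M}\ne0$. For each $m$, choose $b_m$ so large that $J(b_m)$ is defined and $\kappa_m$ is trivial on $1+\varpi_y^{b_m}\mathcal O_y$ for $y\in Y$.

Put $K_m=K^YJ(b_m)$. Let $d_m$ be the character of $J(b_m)$ that is trivial on the unipotent factors and equals $\kappa_m\circ D$ on $J_M$. Since $t$ is central in $M$, the operator $\mathbf U$ on $\mathcal A(K_m^1,W)$ commutes with $K_m$. Put
$$e_m=e_{\bar r}\cdot\lim_{k\to\infty}\mathbf U^{k!}.$$
Condition (T2) follows from the claim, (J) and Lemma 2.1(a).

For (T1), we use Hida's contraction argument. At every level $J(b)$, we have
$$\mathbf U=\nu(t)^{-1}\sum_{x\in N_0/tN_0t^{-1}}xt,\qquad N_0=\prod_{y\in Y}N(\mathcal O_y).$$
If $f$ is fixed by $J(b+1)$, then $tf$ is fixed by $J(b)\cap tJ(b)t^{-1}$. So $\mathbf Uf$ is fixed by $J(b)$. Hence the part on which $\mathbf U$ is invertible does not depend on $b$, and $\mathcal M_m(1)$ does not depend on $m$.

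Proposition 4.1 now gives $\Sigma$. Its level differs from $K$ only at $Y$. In case (O), $\mathbf U$ has a unit eigenvalue on $\Sigma$, so $\Sigma$ is ordinary. ∎

## 7. Proof of Theorem 1

By Lemma 2.2, in case (O) each $\pi_i$ is ordinary. We prove the ordinary assertion under this weaker hypothesis, still assuming that all $\ell$-adic places are split. The case $s=1$ is trivial.

### 7.1. Two summands

Let $\mu$ be the weight of $\pi$. Choose a CM type $\Phi$ as follows.

* In the ordinary case, take the embeddings that induce places of $Y$.
* Otherwise, if there is a split place $\lambda\mid\ell$, take any CM type containing all embeddings that induce $\lambda$.
* In the remaining case (D) holds, and we take any CM type.

Put $\xi=\prod_{\tau\in\Phi}\Psi_\tau^k$, with $k>0$ large and divisible. Then $\bar r(\xi)=1$. At every $\tau\in\Phi$, the exponents of $\pi_1\xi$ exceed those of $\pi_2$ by more than $1$.

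So $\pi'=\pi_1\xi\boxplus\pi_2$ is regular algebraic, of a weight $\mu'$ with $\operatorname{rank}W_{\mu'}>1$. It has the same residual representations $\bar r_i$ as $\pi$, and it satisfies (LR) with the same $\beta$. In the three cases above it satisfies (O), (P) and (D) respectively; for (O) we use Lemma 2.2.

By Lemma 2.1(b), $\pi'$ descends to a definite group $I$. Theorem 2 gives a representation $\Sigma'$ of weight $\mu'$ with
$$\bar r(\Sigma')\cong\bar r(\pi),\qquad\Sigma'_w\cong\mathrm{St}_n(\alpha'),\qquad\alpha'\equiv\beta .$$
It remains to return to weight $\mu$. There are no one-dimensional representations of weight $\mu'$. So, by (2.3), every summand of a space of forms to which $\Sigma'$ contributes has $\mathrm{EP}_\beta\ne0$.

**The general case.** Choose a small level $K$ with $(\Sigma')^K\ne0$, such that $K_\ell$ is pro-$\ell$ and acts trivially on $W_\mu/\varpi$ and $W_{\mu'}/\varpi$. Modulo $\varpi$, both $\mathcal A(K,W_\mu)$ and $\mathcal A(K,W_{\mu'})$ are sums of copies of $\mathcal A(K,\mathcal O/\varpi)$. Hence
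$$\mathrm{EP}_\beta(e_{\bar r}\mathcal A(K,W_\mu))\ne0 .$$

Let $K'\subset K$ be an open normal subgroup that differs from $K$ only at $\ell$. The complexes at level $K'$ consist of free modules over the local ring $\mathcal O[K/K']$. So passing to $K'$ multiplies $\mathrm{EP}_\beta$ by $[K:K']$.

On the other hand, $\mathrm{one}_\beta$ is at most a constant times $[\det K:\det K']$. The ratio $[K:K']/[\det K:\det K']$ is unbounded, since $n\ge2$. So (2.3) gives $\mathrm{st}_\beta\neq0$ in weight $\mu$ for small enough $K'$.

**The ordinary case.** Choose a small level $K$ with $K_\ell=J(b)$ and $J_M$ pro-$\ell$, such that $\Sigma'$ contributes to the ordinary part. On $W_\mu/\varpi$, the operator $\nu(t)^{-1}t$ is the projection onto the lowest weight line. This gives Hida's isomorphism (see [Ger, §2])
$$\mathcal A(K,W_\mu/\varpi)^{\rm ord}\cong\mathcal A(K,\mathcal O/\varpi)^{\rm ord},$$
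which is equivariant for $G$ and for the Hecke operators away from $\ell$. The same holds for $\mu'$. Hence $\mathrm{EP}_\beta(e_{\bar r}\mathcal A(K,W_\mu)^{\rm ord})\ne0$.

On a one-dimensional representation, $\mathbf U$ acts by a unit times $[N_0:tN_0t^{-1}]$. So such a representation is not ordinary, and (2.3) gives $\mathrm{st}_\beta\ne0$.

In both cases, we obtain a representation $\Sigma$ of weight $\mu$ with the required residual representation and component at $w$. By (A1), its base change $\Pi$ is cuspidal. This proves the theorem for $s=2$.

### 7.2. Induction on the number of summands

Let $s>2$. Choose a conjugate self-dual Hecke character $\omega$, unramified at $w$, with exponents in $\frac{n-n_1-n_2}2+\mathbb Z$. One can take either the trivial character or a unitary extension to $\mathbb A_E^\times$ of the quadratic character of $E/F$.

Then $\pi_1\omega\boxplus\pi_2\omega$ is regular algebraic. Its two Galois representations are twists of $r_1$ and $r_2$ by a common character, so it inherits the hypotheses. Apply §7.1 and twist back by $\omega^{-1}$.

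We obtain a conjugate self-dual cuspidal representation $\pi_{12}$ with the same exponents as $\pi_1\boxplus\pi_2$. It is ordinary in the ordinary case. Its component at $w$ is $\mathrm{St}_{n_1+n_2}(\alpha_{12})$, where
$$\alpha_{12}\equiv q^{n_2/2}\alpha_1\equiv q^{-n_1/2}\alpha_2,\qquad\text{so that}\qquad\alpha_3\equiv q^{(n_1+n_2+n_3)/2}\alpha_{12}.$$

Therefore $\pi_{12}\boxplus\pi_3\boxplus\dots\boxplus\pi_s$ has the weight and residual representation of $\pi$, and it satisfies (LR). Its first residual summand is $\bar r_1\oplus\bar r_2$, so (D) is preserved. Induction on $s$ completes the proof. ∎
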